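\documentclass[reqno,oneside]{amsart}
\usepackage[a4paper,textwidth=16.3cm]{geometry}
\usepackage{amssymb,mathtools,esint,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\GL}{GL^+(2)}
\newcommand{\Id}{\mathbf{Id}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\Kir}{\mathsf{T}}
\newcommand{\far}{\mathbf{1}_{\rm far}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pl}{\partial}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\diver}{div}
\numberwithin{equation}{section}

\title[Planar viscoelasticity with linear viscosity]{Global weak solutions in planar nonlinear viscoelasticity: Linear frame-indifferent viscosity and energies of polynomial growth}
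\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a simple Kelvin--Voigt solid at finite strains in two dimensions, with or without inertia. The viscous stress is frame indifferent and linear in the strain rate. The stored energy may be nonconvex, grow polynomially, and blow up under total compression. Assuming that its leading part produces stresses dominated by shear, we prove that the Dirichlet problem has global weak solutions for large data. They are Sobolev homeomorphisms, satisfy the energy inequality, and coincide with the classical solution as long as one exists. The model contains no higher-order gradients. Every energy with polynomially bounded stress meets the assumptions after adding an arbitrarily small multiple of an explicit function of the deformation gradient.
\end{abstract}

\maketitle

\section{Introduction}

The deformation $y$ of a viscoelastic body of Kelvin--Voigt type obeys
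\begin{equation}\label{eq:main}
\rho\,\pl_t^2y-\diver\big(\pl W(\nabla y)+\pl_{\dot F}R(\nabla y,\nabla\pl_ty)\big)=f\qquad\text{in }[0,T]\times\Omega .
\end{equation}
Here $W$ is the stored energy, $R$ is the dissipation potential, and $\rho\ge0$ is the mass density, with $\rho=0$ in the quasi-static case. Two physical requirements make \eqref{eq:main} difficult. The energy should blow up as $\det\nabla y\to0$. Moreover, $R$ must be frame indifferent \cite{Antman}, so the dissipation gives no pointwise control of rotations. Global existence under these requirements is a long-standing problem, see \cite[Section~3]{Ball} and, for a recent account, \cite[Section~2]{Tzavaras}.

There is a global theory in one dimension \cite{AS,MOS,MS}. In higher dimensions, solutions are known near equilibrium \cite{PF} or for short times \cite{LM}. The large-data weak solutions of \cite{Demoulini,FD,KLST,Tvedt} require a monotonicity of the viscous stress which excludes frame indifference. For incompressible Hookean materials in the plane, {\sc Hu and Lin} \cite{HL} construct weak solutions near equilibrium. Another line of research changes the model by adding a second gradient to the energy, which makes $\nabla y$ compact and keeps $\det\nabla y$ away from zero. This is the setting of {\sc Mielke and Roub\'\i\v cek} \cite{MR}, of \cite{BFK,BKS}, and of the frame-indifferent scheme of {\sc Badal, Friedrich, Hor\'ak, Kru\v z\'\i k, and Machill} \cite{BFHKM}. The latter paper, our starting point, notes that the second gradient is still needed in the analysis beyond one dimension, although its simulations omit it.

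In this article we solve \eqref{eq:main} in the plane without higher gradients, for large data, for $\rho\ge0$, and for linear viscosities such as the Newtonian one. A typical admissible energy is
\begin{equation}\label{eq:example}
W(F)=W_0(F)+\nu\,(\lambda_1-\lambda_2)^p\big(1+(\det F)^{1-p}\big)\Big(\frac{|F|^2}{\det F}\Big)^a ,
\end{equation}
where $\lambda_1\ge\lambda_2$ are the singular values of $F$. The part $W_0$ can be any frame-indifferent $C^2$ energy with polynomially bounded stress, for instance a neo-Hookean, Ogden, or multi-well energy with a determinant barrier. The exponents $p$ and $a$ are large, and $\nu>0$ is arbitrary. The second term can also be switched off on any compact set of strains. To the best of our knowledge, this is the first large-data existence theorem for \eqref{eq:main} in more than one dimension which combines linear frame-indifferent viscosity, polynomial coercivity, the determinant constraint, and the energy inequality.

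The main obstacle is concentration. For energies of polynomial growth, the Cauchy stress is as large as the energy and hence only bounded in $L^1$. We gain integrability from the fact that the determinant is a null Lagrangian for planar divergence-free fields. It controls the square of any stress whose principal values have opposite signs and comparable size. A pointwise coercive energy cannot have this property under dilations. We therefore impose it only on a leading part $W_1$ which vanishes on conformal matrices. By the Calder\'on--Zygmund inequality for $y$ and $y^{-1}$, the integral of $W_1$ still controls high moments of $\nabla y$ and $(\nabla y)^{-1}$. This turns $W_0$, including the barrier, into a term of lower order. Oscillations are then excluded by a Gronwall argument at almost every material point. The approximate solutions come from a linear scheme based on the Moreau envelope of $W_1$, which preserves the algebraic form of the stress.

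Several ingredients have a history. The use of null Lagrangians goes back to compensated compactness \cite{Tartar}, and gains of integrability for constrained fields with values in cones are studied in \cite{ADHRS,GRS,Serre}. Propagation of compactness is the method of \cite{FD,Lions} and, for viscoelastic fluids whose relaxation terms control the stress, of \cite{BLLM,Masmoudi}. Our stress estimate with inertia is modeled on the pressure estimate of {\sc Lions} \cite{Lions}. Uniqueness is proved by the relative energy method \cite{Dafermos}.

The result has limits. The model is isothermal, and the proof is two-dimensional. The case $\nu=0$ in \eqref{eq:example} is not covered. Finally, our viscosity is uniformly elliptic in the deformed configuration, whereas \cite{BFHKM,MR} assume ellipticity with respect to the rate of the Cauchy--Green tensor. The two conditions differ at extreme strains.

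Section~\ref{sec:model} contains the model and the results, and Section~\ref{sec:prel} collects tools. Sections~\ref{sec:discrete}--\ref{sec:conv} treat the scheme and the quasi-static problem. Inertia is addressed in Section~\ref{sec:inertia}, and Section~\ref{sec:last} covers uniqueness and examples.

\medskip
\noindent\textbf{Notation:} We write $\GL=\{F\in\R^{2\times2}:\det F>0\}$ and use the Frobenius norm. The conformal and anticonformal parts of a matrix are $F^\pm=\frac12(F\pm\cof F)$, so that
\[
|F|^2=|F^+|^2+|F^-|^2,\qquad 2\det F=|F^+|^2-|F^-|^2 .
\]
For symmetric $F$, the matrix $F^-$ is the deviatoric part. Given a motion $y$, we set $u=\pl_ty$, $F=\nabla y$, $G=\nabla u$, and $\xi(t)=y(t)^{-1}$, and likewise with indices. We write $a\lesssim b$ for $a\le Cb$.

\section{The model}\label{sec:model}

Let $\Omega\subset\R^2$ be a bounded, simply connected Lipschitz domain. Let $I=[0,T]$ with $T>0$ arbitrary, and fix $p\ge6$. For $F\in\GL$ we put $J=\det F$ and
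\begin{gather*}
K=\frac{|F|^2}{2J}=1+\frac{|F^-|^2}{J},\qquad \Lambda=|F|+|F^{-1}|,\\
\Gamma=|F|^p+J|F^{-1}|^p,\qquad \Gamma^-=|F^-|^p+J|(F^{-1})^-|^p=|F^-|^p(1+J^{1-p}).
\end{gather*}
From $J|F^{-1}|^2=2K\ge2$ and $J^{-p/2}\le1+J^{1-p}$ we get
\begin{equation}\label{eq:growth}
K+J+J^{-1}\lesssim\Lambda^2,\qquad \Lambda^{p-2}+K^{p/2}\lesssim\Gamma\lesssim\Lambda^p,\qquad K^{p/2}\lesssim1+\Gamma^- .
\end{equation}

\subsection{The variational setting}\mbox{}

\noindent\textbf{Stored energy:} We assume that $W=W_0+W_1$. With the Kirchhoff stress $\Kir(F)=\pl W_1(F)F^T$ of the leading part, we require:
\begin{enumerate}[label=(W.\arabic*)]
\item\label{W1} $W_0,W_1\in C^2(\GL)$ are frame indifferent;
\item\label{W2} $|\pl W_0|\lesssim\Lambda^{p/2-2}$;
\item\label{W3} $W_1\ge0$, $W_1(F)=0$ if $F^-=0$, $\Gamma^-\lesssim1+W_1$, and $|\Kir|\lesssim W_1+\Gamma$;
\item\label{W4} Shear dominance: $|\Kir^+|\le\kappa|\Kir^-|$ for some $\kappa<1$.
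\end{enumerate}
No convexity is assumed. For $\rho>0$ only, we also need:
\begin{enumerate}[label=(W.5)]
\item\label{W5} $p\ge100$, $\kappa\le1/(2C_3)$ with the absolute constant $C_3$ from \eqref{eq:CZ} below, and $|\pl\Kir(F)[LF]|\lesssim\Lambda^2(1+|\Kir(F)|)|L|$ for all $L\in\R^{2\times2}$.
\end{enumerate}

\noindent\textbf{Dissipation mechanism:} Let $R(F,G)=\frac12V(C)[\dot C,\dot C]$, where $C=F^TF$, $\dot C=G^TF+F^TG$, and the symmetric tensor $V$ is locally Lipschitz. In terms of the spatial strain rate $D=\operatorname{sym}(GF^{-1})=\frac12F^{-T}\dot CF^{-1}$, we assume:
\begin{enumerate}[label=(D)]
\item\label{D} $c_0J|D^-|^2\le2R(F,G)\le C_0J|D|^2$ for some $c_0,C_0>0$.
\end{enumerate}
This includes the Newtonian law with positive shear viscosity and nonnegative bulk viscosity. Since $\cof\nabla u$ is divergence free, the viscous and total stresses in \eqref{eq:main} may be replaced by
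\[
\B(F)G=\pl_{\dot F}R(F,G)+\tfrac{c_0}{2}\cof G,\qquad \bP(F,G)=\B(F)G+\pl W(F).
\]

\noindent\textbf{Data:} Let $f\in L^2(I;L^3(\Omega;\R^2))$ and $u_0\in L^2(\Omega;\R^2)$. The initial and boundary values are given by a map $y_0\in W^{1,p}_{\rm loc}(\R^2;\R^2)$ which is the identity outside a bounded set. We require that $F_0=\nabla y_0\in\GL$ a.e.\ and $W_1(F_0)\in L^1(\R^2)$. If $\Omega$ is smooth, every smooth orientation-preserving embedding of $\overline\Omega$ has such an extension. We set $\Omega'=y_0(\Omega)$.

\begin{definition}[Weak solutions]\label{def:weak}
A map $y$ with $y-y_0\in L^\infty(I;W^{1,p}_0(\Omega))\cap H^1(I;W^{1,3/2}_0(\Omega))$, $y(0)=y_0$, and $J>0$ a.e.\ is a \emph{weak solution} if
\[
W_1(F)+\rho|u|^2\in L^\infty(I;L^1(\Omega)),\qquad J|GF^{-1}|^2\in L^1(I\times\Omega),\qquad \pl W(F)\in L^{7/5}(I;L^{7/5}_{\rm loc}(\Omega)),
\]
if for all $\varphi\in C_c^\infty([0,T)\times\Omega;\R^2)$
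\begin{equation}\label{eq:weak}
\int_I\int_\Omega\big(\pl W(F)+\pl_{\dot F}R(F,G)\big):\nabla\varphi-\rho u\cdot\pl_t\varphi=\int_I\int_\Omega f\cdot\varphi+\rho\int_\Omega u_0\cdot\varphi(0),
\end{equation}
and if for a.e.\ $t\in I$
\begin{equation}\label{eq:energy}
\int_\Omega\frac\rho2|u(t)|^2+W(F(t))+\int_0^t\int_\Omega2R(F,G)\le\int_\Omega\frac\rho2|u_0|^2+W(F_0)+\int_0^t\int_\Omega f\cdot u .
\end{equation}
\end{definition}

\subsection{Discretization in time}\label{sec:scheme}
The approximation has three parameters $\eps$, $N$, and $n$, which are removed in reverse order. First, for $\eps\in(0,1]$ we relax the inertia and consider
\begin{equation}\label{eq:relaxed}
\rho\,\pl_tz-\diver\bP(F,G)=f,\qquad \eps\,\pl_tz+z=u,\qquad z(0)=u_0^\eps,
\end{equation}
where $u_0^\eps\in L^3(\Omega)$ is bounded in $L^2(\Omega)$ and tends to $u_0$ there. For $\rho=0$ this is \eqref{eq:main}. Note that
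\[
\rho\int_0^t\int_\Omega\pl_tz\cdot u=\mathcal E(t)-\mathcal E(0),\qquad \mathcal E(t):=\frac\rho2\|z(t)\|_{L^2}^2+\frac\rho\eps\int_0^t\|u-z\|_{L^2}^2 .
\]

Second, we embed the body in a very viscous periodic medium. Let $Q$ be an open square containing $\overline\Omega$ and the support of $y_0-\mathbf{id}$, and extend $y_0-\mathbf{id}$ periodically. Set $\alpha_N=1$ in $\Omega$ and $\alpha_N=M_N$ in $Q\setminus\Omega$, where $M_N\ge N$ is chosen in Proposition~\ref{prop:discrete}. Let $S_N^0=\chi_N\pl W_0$, where $\chi_N\in C_c^\infty(\GL;[0,1])$ equals one on $\{\Lambda\le N\}$. Velocities are taken in
\[
\mathcal V=\Big\{\varphi\in H^1_{\rm loc}(\R^2;\R^2):\ \nabla\varphi\text{ is $Q$-periodic},\ \int_{Q\setminus\Omega}\varphi=0\Big\}.
\]
The mean of $\nabla\varphi$ is left free. Bogovski\u\i's operator provides a bounded linear map $\mathcal B\colon L^3(\Omega)\to W^{1,3}_0(Q)\subset C^{1/3}(\overline Q)$ with $\int_Q\mathcal Bg:\nabla\varphi=\int_\Omega g\cdot\varphi$ for all $\varphi\in\mathcal V$.

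Third, choose $L_n\ge n$ such that $n^2\int_{Q\cap\{W_1(F_0)>L_n\}}|F_0|^2\le1$. Let $\beta_n\in C^2([0,L_n+1))$ be convex, with $\beta_n(s)=s$ for $s\le L_n$ and $\beta_n(s)\to\infty$ as $s\to L_n+1$. On $\mathcal U_n=\{A\in\GL:W_1(A)<L_n+1\}$ define
\[
U_n(A)=\beta_n(W_1(A))+n^{-2}(1-n|A|)_+^3,
\]
and consider the Moreau envelope
\begin{equation}\label{eq:moreau}
\hat U_n(F)=\min_{A\in\mathcal U_n}\Big\{U_n(A)+\frac n2|F-A|^2\Big\},\qquad F\in\R^{2\times2}.
\end{equation}
Let $\tau=\tau_n$ be a time step with $T/\tau\in\mathbb N$, and let $y_n(0)=y_0$. For $t\in((k-1)\tau,k\tau]$ put $\underline F_n(t)=F_n((k-1)\tau)$, let $A_n(t)$ be a minimizer in \eqref{eq:moreau} for $\underline F_n(t)$, and set $S_n=n(\underline F_n-A_n)$. The velocity $u_n(t)\in\mathcal V$ is determined by the linear problem
\begin{equation}\label{eq:scheme}
\int_QP_n:\nabla\varphi=0\quad\text{for all }\varphi\in\mathcal V,\qquad P_n:=\alpha_N\B(A_n)G_n+S_n+S_N^0(A_n)-\Phi_n,
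\end{equation}
where $\Phi_n=\mathcal B(f-\rho\,\pl_tz_n)$, $\eps\pl_tz_n+z_n=u_n$ in $\Omega$, and $z_n(0)=u_0^\eps$.

\subsection{Main results}

\begin{theorem}[Global existence]\label{thm:main}
Assume \ref{W1}--\ref{W4} and \ref{D}, and also \ref{W5} if $\rho>0$. Then a weak solution exists for all data as above. For every $t\in I$, the map $y(t)$ is a homeomorphism of $\overline\Omega$ onto $\overline{\Omega'}$, and $y^{-1}\in L^\infty(I;W^{1,p}(\Omega'))$.

If $\rho=0$, the stress $P=\pl W(F)+\pl_{\dot F}R(F,G)$ of this solution satisfies $J^{-1}|PF^T|^2\in L^1(I;L^1_{\rm loc}(\Omega))$, and the local energy balance
\begin{equation}\label{eq:local}
\pl_tW(F)+2R(F,G)=\diver(P^Tu)+f\cdot u
\end{equation}
holds in the sense of distributions.
\end{theorem}

\begin{theorem}[Weak--strong uniqueness]\label{thm:unique}
Assume \ref{W1}--\ref{W4} and \ref{D}, and let $\rho\ge0$. If $\tilde y\in C^3(I\times\overline\Omega;\R^2)$ is a solution with $\min\det\nabla\tilde y>0$, then every weak solution with the same data equals $\tilde y$.
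\end{theorem}

\begin{corollary}[Admissible energies]\label{cor:example}
Let $W_0\in C^2(\GL)$ be frame indifferent with $|\pl W_0|\lesssim\Lambda^l$ for some $l$. There are $p$ and $a$ such that \eqref{eq:example} satisfies \ref{W1}--\ref{W5} for every $\nu>0$. Moreover, for every compact subset of $\GL$ there is an energy $W\ge W_0$ of polynomial growth which satisfies \ref{W1}--\ref{W5} and equals $W_0$ on that set.
\end{corollary}

\section{Preliminaries}\label{sec:prel}

\subsection{Matrix calculus}
For $F\in\GL$ we measure rates and stresses in the deformed configuration by
\[
|G|_F=J^{1/2}|GF^{-1}|,\qquad |P|_{F^*}=J^{-1/2}|PF^T|=|\cof P|_F .
\]
Then $|P:G|\le|P|_{F^*}|G|_F$, and the squares of both norms lie between $(2K)^{-1}|\cdot|^2$ and $2K|\cdot|^2$. In particular, H\"older's inequality gives
\begin{equation}\label{eq:holder}
\|G\|_{L^{3/2}}^2\lesssim\|K\|_{L^3}\int|G|_F^2,\qquad \|P\|_{L^{3/2}}^2\lesssim\|K\|_{L^3}\int|P|_{F^*}^2 .
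\end{equation}

\begin{lemma}[Algebraic estimates]\label{lem:algebra}
There is $\vartheta<1$ such that
\[
|G|_F^2\lesssim\B(F)G:G,\quad |\B(F)G|_{F^*}\lesssim|G|_F,\quad |\pl W_0|_{F^*}^2\lesssim\Gamma^\vartheta,\quad |\pl W_1|_{F^*}^2\lesssim-\det\pl W_1 .
\]
If a matrix $S$ satisfies $|S|_{F^*}^2\lesssim K-\det S$, then for every $Z$
\begin{equation}\label{eq:det}
-\det(S+Z)\ge c|S|_{F^*}^2-C\big(K+|Z|_{F^*}^2\big).
\end{equation}
\end{lemma}

\begin{proof}
For $L=GF^{-1}$ we have $|D^-|^2=|L^-|^2=\frac12|L|^2-\det L$. Hence $\B(F)G:G=2R+c_0\det G\ge\frac{c_0}2|G|_F^2$. The second estimate follows from the upper bound in \ref{D}. By \ref{W2} and \eqref{eq:growth}, $|\pl W_0|^2_{F^*}\lesssim K\Lambda^{p-4}\lesssim\Gamma^\vartheta$ with $\vartheta=\frac2p+\frac{p-4}{p-2}<1$. By \ref{W4}, $J\det\pl W_1=\det\Kir\le-c|\Kir|^2$. Finally, \eqref{eq:det} follows from $\det(S+Z)\le\det S+|S|_{F^*}|Z|_{F^*}+\frac12|Z|_{F^*}^2$.
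\end{proof}

\subsection{Deformations of finite distortion}
The boundedness of the Beurling transform \cite[Chapter~4]{AIM} means that
\begin{equation}\label{eq:CZ}
\|\nabla\varphi\|_{L^s}\le C_s\|(\nabla\varphi)^-\|_{L^s},\qquad1<s<\infty,
\end{equation}
for compactly supported $\varphi\colon\R^2\to\R^2$. Cutting off on large balls gives the same inequality on a fundamental domain when $\varphi$ is periodic with respect to any lattice.

We extend $\Gamma^-$ by zero at $F=0$ and by $+\infty$ at all other matrices outside $\GL$. It is then a convex, lower semicontinuous function of $(F^-,J)$. We call $y\in H^1_{\rm loc}(\R^2;\R^2)$ \emph{admissible} if $\nabla y$ is $Q$-periodic, its mean $\bar F$ satisfies $|\bar F-\Id|\le\frac12$, and $\int_Q\Gamma^-(\nabla y)<\infty$.

\begin{lemma}[Injectivity and coercivity]\label{lem:homeo}
An admissible map $y$ is a homeomorphism of $\R^2$ with $J>0$ a.e. Both $y$ and $\xi=y^{-1}$ belong to $W^{1,p}_{\rm loc}$, and
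\begin{equation}\label{eq:coercive}
\int_Q\Gamma(F)\lesssim1+\int_Q\Gamma^-(F).
\end{equation}
\end{lemma}

\begin{proof}
Applying \eqref{eq:CZ} to mollifications of $y-\bar Fx$ bounds $\int_Q|F|^p$. At a.e.\ point either $J>0$ or $F=0$, and the distortion $K$ is locally integrable by \eqref{eq:growth}. Nonconstant planar $H^1_{\rm loc}$-maps with these two properties are open and discrete \cite{IS}. If they are injective, then $J>0$ a.e.\ \cite{KM} and the inverse lies in $H^1_{\rm loc}$ \cite{HK}.

Since $y-\bar Fx$ is bounded, $y$ is proper and has degree one. Every preimage of a point has positive local index, so $y$ is a homeomorphism. As $p>2$, the map $y$ is differentiable a.e.\ and preserves null sets. Thus $\nabla\xi\circ y=F^{-1}$ a.e., and we may change variables. Now \eqref{eq:CZ} for the periodic map $\xi-\bar F^{-1}\mathbf{id}$ on the fundamental domain $y(Q)$ bounds $\int_QJ|F^{-1}|^p$.
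\end{proof}

A weak solution, extended by $y_0$, is admissible at every time by lower semicontinuity. Hence $\Gamma(F)\in L^\infty(I;L^1)$, and $W_0(F)$ is integrable as well. Since $y(t)=y_0$ on the Jordan curve $\pl\Omega$, we have $y(t)(\Omega)=\Omega'$.

\begin{lemma}[Test functions of finite dissipation]\label{lem:test}
Let $y$ be admissible and let $\diver P=0$ in an open set $U$, with $|P|_{F^*}\in L^2_{\rm loc}(U)$. If $\varphi\in W^{1,3/2}(U;\R^2)$ has compact support and $|\nabla\varphi|_F\in L^2(U)$, then $\varphi\circ\xi\in H^1$ and $\int_UP:\nabla\varphi=0$.
\end{lemma}

\begin{proof}
By \eqref{eq:holder}, $P\in L^{3/2}_{\rm loc}$. Testing with $\psi\circ y$ for $\psi\in C_c^\infty(y(U))$ shows that the Cauchy stress $\sigma=(J^{-1}PF^T)\circ\xi\in L^2_{\rm loc}$ is divergence free. For smooth $\varphi$ we have $\int|\nabla(\varphi\circ\xi)|\le\int|\nabla\varphi||F|$. By approximation, $\varphi\circ\xi\in W^{1,1}$ in general, with gradient $(\nabla\varphi F^{-1})\circ\xi\in L^2$. Hence $\int P:\nabla\varphi=\int\sigma:\nabla(\varphi\circ\xi)=0$.
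\end{proof}

The condition $|\nabla\varphi|_F\in L^2$ is preserved under multiplication by a smooth cut-off, because $K\in L^3$ and $W^{1,3/2}\subset L^6$. For a weak solution, the choice $P=\cof G$ and $\varphi=u$, extended by zero, yields
\begin{equation}\label{eq:BR}
\int_\Omega\B(F)G:G=\int_\Omega2R(F,G)\qquad\text{for a.e.\ }t.
\end{equation}

\subsection{A relative energy}\label{sec:relative}
Let $\mathcal N\subset\GL$ be compact. Choose $\delta>0$ such that the closed $2\delta$-neighborhood of $\mathcal N$ lies in $\GL$. Let $W_c\in C^2_c(\GL)$ satisfy $0\le W_c\le W_1$, with $W_c=W_1$ on this neighborhood, and extend it by zero. For $F\in\GL$ and $\hat F\in\mathcal N$ define
\[
\omega=\omega(F,\hat F)=h(F-\hat F)+(W_1-W_c)(F),\qquad h(X)=\sqrt{1+|X|^2}-1 .
\]
We say that $F$ is \emph{far} if $|F-\hat F|>\delta$ and \emph{near} otherwise. With constants depending on $\mathcal N$, assumption \ref{W3} and \eqref{eq:growth} give
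\begin{gather}
(K+W_1)\far+|F-\hat F|^2(1-\far)+|(F-\hat F)^-|^p\lesssim\omega,\label{eq:omega1}\\
J|(F^{-1}-\hat F^{-1})^-|^p\lesssim\omega+|F-\hat F|^p,\qquad \Gamma\far\lesssim|F-\hat F|^p+J|F^{-1}-\hat F^{-1}|^p .\label{eq:omega2}
\end{gather}
In \eqref{eq:omega2} we used that $1+J\lesssim|F-\hat F|^p$ if $F$ is far.

\begin{lemma}[Pointwise stability]\label{lem:pointwise}
For all matrices $G$, $\hat G$, and $L$,
\begin{multline*}
\pl(W_1-W_c)(F):G+\pl h(F-\hat F):(G-\hat G)\le\big(\bP(F,G)-\bP(\hat F,\hat G)\big):(G-LF)\\
+C\big(1+|\hat G|^2+|L|^2\big)(\omega+\Gamma\far)+C|L\hat F-\hat G|^2 .
\end{multline*}
\end{lemma}

\begin{proof}
Put $g=1+|\hat G|^2+|L|^2$. If $F$ is near, the first term on the left vanishes, and
\begin{align*}
\bP(F,G)-\bP(\hat F,\hat G)&=\B(F)(G-\hat G)+O(\sqrt{g\omega}),\\
G-LF&=G-\hat G+O(\sqrt{g\omega}+|L\hat F-\hat G|).
\end{align*}
The claim follows from the positivity of $\B(F)$ and $|\pl h|^2\lesssim h$. Now let $F$ be far. The squared norms $|\cdot|_F^2$ of $LF$ and $|\cdot|_{F^*}^2$ of $\pl W_0$ and $\bP(\hat F,\hat G)$ are bounded by $Cg\Gamma$. So the product on the right is at least $\pl W_1:G+c|G|_F^2-|\Kir||L|-Cg\Gamma$. Since $\pl W_c$ and $\pl h$ are bounded, the left side is at most $\pl W_1:G+c|G|_F^2+CgK$. We conclude with \ref{W3} and \eqref{eq:omega1}.
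\end{proof}

Fix $\zeta\in C_c^\infty(B_1;[0,1])$ with $\zeta=1$ on $B_{1/2}$. For a ball $B_r=B_r(x_0)$ we write
\[
\zeta_r(x)=\zeta\Big(\frac{x-x_0}r\Big),\qquad \eta=\frac{\zeta_r^p}{\int\zeta_r^p},\qquad \av g=\int\eta g .
\]

\begin{lemma}[Local coercivity]\label{lem:localcoercive}
Let $y$ be admissible, let $\ell$ be affine with $\nabla\ell=\hat F\in\mathcal N$, and put $d=r^{-1}\sup_{B_r}|y-\ell|$. Then
\[
\av{\Gamma(F)\far}\lesssim\av{\omega(F,\hat F)}+d^p\fint_{B_r}\Gamma(F).
\]
\end{lemma}

\begin{proof}
We have $|\xi-\ell^{-1}|\lesssim dr$ on $y(B_r)$. Applying \eqref{eq:CZ} to $\zeta_r(y-\ell)$ and to $(\zeta_r\circ\xi)(\xi-\ell^{-1})$ gives
\begin{align*}
\av{|F-\hat F|^p}&\lesssim\av{|(F-\hat F)^-|^p}+d^p,\\
\av{J|F^{-1}-\hat F^{-1}|^p}&\lesssim\av{J|(F^{-1}-\hat F^{-1})^-|^p}+d^p\fint_{B_r}J|F^{-1}|^p .
\end{align*}
Now use \eqref{eq:omega1}--\eqref{eq:omega2}.
\end{proof}

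\subsection{Blow-up at material points}
In this subsection $B$ is an open square. A quantity $q_{r,n}$ is called $O(1)$ if $\limsup_{r\to0}\limsup_{n\to\infty}|q_{r,n}|$ is finite, and $o(1)$ if this iterated limit is zero.

\begin{lemma}[Regular points]\label{lem:points}
Let $y(0)=y_0$, $\Gamma(F)\in L^\infty(I;L^1(B))$, and $G\in L^{3/2}(I\times B)$. For a.e.\ $x_0\in B$, the path $F_*=F(\cdot,x_0)$ is absolutely continuous with values in $\GL$, and as $r\to0$
\begin{equation}\label{eq:points}
\fint_{B_r}\sup_I|F-F_*|^3\to0,\qquad \frac1r\sup_{I\times B_r}|y(t,x)-y(t,x_0)-F_*(t)(x-x_0)|\to0 .
\end{equation}
If $(F_n)$ is bounded in $L^{3/2}(I\times B)$ and $\int_I\av{h(F_n-F_*)}=o(1)$ for a.e.\ $x_0$, then $F_n\to F$ in $L^1(I\times B)$.
\end{lemma}

\begin{proof}
By \eqref{eq:growth}, $F^{-1}\in L^4$, so $L=GF^{-1}\in L^1(I\times B)$. For a.e.\ $x_0$ the path solves $\pl_tF=LF$ with an integrable coefficient, and its determinant stays positive. Since $|F|^2|G|\in L^1$, we have $F\in L^3(B;C(I))$. Thus \eqref{eq:points} holds at Lebesgue points, the second part by Morrey's inequality. For the last claim, let $q$ be a weak limit point of $\int_I|F_n-F|\,dt$ in $L^{3/2}(B)$. By Jensen's inequality and \eqref{eq:points}, $\av q\to0$ as $r\to0$ for a.e.\ $x_0$. Hence $q=0$.
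\end{proof}

Without inertia, the velocities may oscillate in time. The next lemma differentiates a whole sequence in space despite such oscillations.

\begin{lemma}[Uniform differentiability]\label{lem:diff}
Let $\mathcal H$ be a separable Hilbert space and let $(a_n)$ be bounded in $W^{1,3/2}(B;\mathcal H)$. There is a subsequence such that for a.e.\ $x_0\in B$ one can find affine maps $\ell_{r,n}\colon\R^2\to\mathcal H$ with
\[
\frac1r\Big(\fint_{B_r}\|a_n-\ell_{r,n}\|_{\mathcal H}^3\Big)^{1/3}=o(1).
\]
\end{lemma}

\begin{proof}
Enumerate the dyadic subsquares of $B$, and let $m_{n,i}$ be the mean of $a_n$ on the $i$-th one. Almost all values of $a_n$ lie in the closed span of $(m_{n,i})_i$. The Gram--Schmidt procedure gives a linear isometry $O_n$ from this span into $\ell^2$ with $O_nm_{n,i}\in\operatorname{span}\{e_1,\dots,e_i\}$. By the Sobolev--Poincar\'e inequality, the $L^3$-distance of $a_n$ from its averages on the squares of generation $j$ is at most $C2^{-j/3}$. Therefore $(O_na_n)$ is precompact in $L^3(B;\ell^2)$, and a subsequence converges to some $a\in W^{1,3/2}(B;\ell^2)$. At a Lebesgue point of $\nabla a$, the same inequality provides affine maps $\ell_r$ with $r^{-3}\fint_{B_r}\|a-\ell_r\|^3\to0$. Take $\ell_{r,n}=O_n^*\ell_r$.
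\end{proof}

\section{Existence of time-discrete solutions}\label{sec:discrete}

In this section $\eps$ and $N$ are fixed. We put $\gamma_n(t)=1+\|\Phi_n(t)\|_{C^{1/3}}$.

\begin{proposition}[Well-definedness and a priori bounds]\label{prop:discrete}
There are $M_N\ge N$ and steps $\tau_n$ for which the scheme is well defined, with $G_n,P_n\in L^2(I\times Q)$, and the following properties hold.
\begin{enumerate}[label=\rm(\roman*)]
\item $S_n=\pl U_n(A_n)$, and $|S_n|_{A_n^*}^2\lesssim K(A_n)-\det S_n$ for large $n$.
\item There are $\varrho_n\to0$ in $L^1(Q)$ such that, for all $t$ and a.e.\ in $Q$,
\begin{equation}\label{eq:chain}
W_1(A_n(t))+\frac n2|\underline F_n(t)-A_n(t)|^2\le W_1(F_0)+\int_0^tS_n:G_n\,ds+\varrho_n .
\end{equation}
\item $A_n-F_n\to0$ in $L^\infty(I;L^2(Q))$, the means satisfy $|\bar F_n(t)-\Id|\le\frac12$, and, uniformly in $n$,
\[
\sup_I\int_Q\big(W_1(A_n)+|F_n|^2\big)+\int_I\int_Q\big(|G_n|_{A_n}^2+|S_n|_{A_n^*}^2\big)+\int_I\gamma_n^2\le C .
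\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1 (The envelope):} The distortion $K$ is bounded on $\mathcal U_n$. Hence a minimizing sequence in \eqref{eq:moreau} can leave $\mathcal U_n$ only through $A=0$, where the lower limit of the functional is at least $n^{-2}+\frac n2|F|^2$. Take a rotation $O$ with $O:F\ge0$. Since $W_1(sO)=0$, the competitor $sO$ gives a strictly smaller value for small $s>0$. So the minimum is attained. The minimizers form a compact set which depends upper semicontinuously on $F$, and we fix a Borel selection.

If $A$ is a minimizer, then $S=n(F-A)=\pl U_n(A)=\beta_n'\pl W_1(A)+O(1/n)$. This gives (i) by Lemma~\ref{lem:algebra}. Using $A$ as a competitor for $F'$, we also obtain
\begin{equation}\label{eq:semiconcave}
\hat U_n(F')\le\hat U_n(F)+S:(F'-F)+\tfrac n2|F'-F|^2,\qquad |S|^2\le2n\hat U_n(F)\le2+n^2|F|^2 .
\end{equation}

\emph{Step 2 (Solvability and choice of the step):} For fixed $n$, the tensor $\B(A_n)$ is bounded and uniformly positive. Insert $\pl_tz_n=(u_n-z_n)/\eps$ in \eqref{eq:scheme}. By the Lax--Milgram lemma, $u_n(t)$ is a bounded affine function of $z_n(t)$. Hence on each time interval $z_n$ solves a linear differential equation in $L^3(\Omega)$, and the scheme is well defined. With constants $C_n$ independent of $\tau$,
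\[
\|G_n(t)\|_{L^2}\le C_n\big(1+\|f(t)\|_{L^3}+\|z_n(t)\|_{L^2}+\|\underline F_n(t)\|_{L^2}\big).
\]
By Gronwall's lemma, $g(x)=\|G_n(\cdot,x)\|_{L^2(I)}$ satisfies $\|g\|_{L^2(Q)}\le C_n$. Moreover, $\sup_I|S_n|\le C_n(1+|F_0|+g)$. Summation of \eqref{eq:semiconcave} gives
\[
\hat U_n(\underline F_n(t))\le\hat U_n(F_0)+\int_0^tS_n:G_n\,ds+\sqrt\tau\,g\sup_I|S_n|+\frac{n\tau}2g^2 .
\]
By the choice of $L_n$, $(\hat U_n(F_0)-W_1(F_0))_+\to0$ in $L^1(Q)$. For any given $M_N$ we can thus choose $\tau_n$ so small that (ii) holds with $\|\varrho_n\|_{L^1}\le C/n$ and $\sup_I\|F_n-\underline F_n\|_{L^2}\le1/n$.

\emph{Step 3 (Energy estimate):} Integrate \eqref{eq:chain} and test \eqref{eq:scheme} with $u_n$. We get
\begin{multline}\label{eq:discreteenergy}
\mathcal E_n(t)+\int_Q\Big(W_1(A_n(t))+\frac n2|\underline F_n(t)-A_n(t)|^2\Big)+\int_0^t\int_Q\big(\alpha_N\B(A_n)G_n+S_N^0(A_n)-\mathcal Bf\big):G_n\\
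\le\mathcal E_n(0)+\int_QW_1(F_0)+\frac Cn .
\end{multline}
Since $|S_N^0-\mathcal Bf|_{A_n^*}^2\le C_N(1+\|f\|_{L^3}^2)(1+W_1(A_n))$, Gronwall's lemma bounds the first integral and $\int_I\int_Q\alpha_N|G_n|_{A_n}^2$, independently of $n$ and $M_N$. In particular, $A_n-F_n\to0$ and $\|G_n\|_{L^1(I\times(Q\setminus\Omega))}\le C_NM_N^{-1/2}$. The set $Q\setminus\Omega$ contains a full horizontal and a full vertical strip, so $|\pl_t\bar F_n|\lesssim\|G_n\|_{L^1(Q\setminus\Omega)}$. We fix $M_N$ so large that $|\bar F_n-\Id|\le\frac12$. Then $F_n$ is bounded in $L^\infty(I;L^2)$ by \eqref{eq:CZ} and \ref{W3}. By \eqref{eq:holder}, $u_n$ and $z_n$ are bounded in $L^2(I;L^3)$, which bounds $\gamma_n$.

\emph{Step 4 (Stress estimate):} By \eqref{eq:scheme}, $P_n(t)$ is periodic and divergence free. Its mean is zero, because $\mathcal V$ contains maps with any constant gradient. So $\cof P_n(t)$ is the gradient of a periodic $H^1$-map, and $\int_Q\det P_n(t)=0$. Integrating \eqref{eq:det} with $S=S_n$ and $Z=P_n-S_n$ gives
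\[
\int_Q|S_n|_{A_n^*}^2\le C_N\int_Q\big(|G_n|_{A_n}^2+\gamma_n^2K(A_n)\big).
\]
This completes the proof of (iii).
\end{proof}

\section{Convergence of time-discrete solutions}\label{sec:conv}

\subsection{Strong convergence of the deformation gradients}
We use the following result twice, with alternative (a) as $n\to\infty$ and with alternative (b) as $N\to\infty$.

\begin{proposition}[Compactness]\label{prop:compact}
Let $B$ and $y$ be as in Lemma~\ref{lem:points}, and let $\alpha>0$ be a constant. Suppose that $y_n\rightharpoonup y$ in $H^1(I;W^{1,3/2}(B))$, that $y_n(0)=y_0$, and that
\[
P_n=\alpha\B(A_n)G_n+S_n+S^0_n(A_n)-\Phi_n
\]
is divergence free in $B$ for a.e.\ $t$, where $A_n$ takes values in $\GL$. Assume the following.
\begin{enumerate}[label=\rm(C.\arabic*)]
\item\label{C1} $A_n-F_n\to0$ in $L^\infty(I;L^1(B))$. For each compact subset of $\GL$ and all large $n$, the maps $S_n^0$ are uniformly bounded in $C^1$ on this set, and $S_n=\pl W_1(A_n)$ whenever $A_n$ belongs to it.
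\item\label{C2} $|S_n|^2_{A_n^*}\lesssim K(A_n)-\det S_n$, and $W_1(A_n(t))\le W_1(F_0)+\int_0^tS_n:G_n\,ds+\varrho_n$ with $\varrho_n\to0$ in $L^1(B)$.
\item\label{C3} With $\gamma_n=1+\|\Phi_n\|_{C^{1/3}(B)}$, the following functions are bounded in $L^1(I\times B)$:
\[
e_n=|G_n|_{A_n}^2+|S_n|_{A_n^*}^2+|S^0_n(A_n)|_{A_n^*}^2+\gamma_n^2K(A_n).
\]
\item\label{C4} One of the following holds:
\begin{enumerate}[label=\rm(\alph*)]
\item The maps $S_n^0$ are uniformly bounded, and $G_n,P_n\in L^2(I\times B)$.
\item The maps $y_n(t)$ are admissible, $y_n\to y$ uniformly, $A_n=F_n$, $|S_n^0(F)|^2_{F^*}\lesssim\Gamma(F)$ on $\GL$, and $\Gamma(F_n)$ is bounded in $L^1(I\times B)$.
\end{enumerate}
\end{enumerate}
Then $F_n\to F$ in $C(I;L^1(B))$.
\end{proposition}

\begin{proof}
The $F_n$ are equicontinuous in time, so it suffices to find a subsequence converging in $L^1(I\times B)$.

\emph{Step 1 (Choice of the point):} Let $k_n=\operatorname{ess\,sup}_IK(A_n)$, and write $\|\cdot\|$ for the norm of $L^2(I)$. By \eqref{eq:growth}, \ref{W3}, and \ref{C2}, we have $k_n^3\lesssim1+W_1(F_0)+|\varrho_n|+\int_Ie_n$. So $m_n=k_n^3+\int_Ie_n$ is bounded in $L^1(B)$, and pointwise
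\[
\|G_n\|^{3/2}+\|P_n\|^{3/2}\lesssim k_n^{3/4}\Big(\int_Ie_n\Big)^{3/4}\lesssim m_n .
\]
In case (b) we add $\int_I\Gamma(F_n)$ to $m_n$. Write $\cof P_n=\nabla w_n$. After subtracting spatial means, $(u_n,w_n)$ is bounded in $W^{1,3/2}(B;L^2(I;\R^4))$. We pass to a subsequence for which Lemma~\ref{lem:diff} applies and $m_n$ converges weakly$^*$ to a measure.

Fix a point $x_0$ at which this measure has finite upper density, the conclusions of Lemmas~\ref{lem:points} and \ref{lem:diff} hold, and $W_1(F_0)$ has a Lebesgue point. Almost every point qualifies. Let $\mathcal N$ be a compact neighborhood of $F_*(I)$ in $\GL$. From now on, constants may depend on $x_0$, and estimates hold for small $r$ and $n\ge n(r)$. We drop the index $n$ and set
\[
\hat F=\av{F},\quad\hat G=\av G=\pl_t\hat F,\quad\hat P=\av P,\quad g=\av e,\quad\omega=\omega(A,\hat F),\quad X=\av\omega .
\]
For fixed $r$, the means $\hat F$ converge uniformly as $n\to\infty$. Thus $\sup_I|\hat F-F_*|=o(1)$, and $\hat F\in\mathcal N$. Since $\fint_{B_r}m=O(1)$, we have $\int_Ig=O(1)$ and $\gamma^2+|\hat G|^2\lesssim g$.

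\emph{Step 2 (Two null Lagrangians):} We claim that
\begin{equation}\label{eq:null}
\int_I\big|\av{(P-\hat P):(G-\hat G)}\big|+\big|\av{\det(P-\hat P)}\big|\,dt=o(1).
\end{equation}
The first average equals $\av{(P-\hat P):\nabla a}$ for $a=u$, and twice the second equals the same expression for $a=w$. Let $\ell$ be the affine approximation of $a$ from Lemma~\ref{lem:diff}. As $\av{P-\hat P}=0$,
\[
\av{(P-\hat P):\nabla a}=\av{(P-\hat P):\nabla(a-\ell)}=-\int(P-\hat P):\big((a-\ell)\otimes\nabla\eta\big).
\]
The integration by parts is standard in case (a) and follows from Lemma~\ref{lem:test} in case (b). The $L^1(I)$-norm of the right side is at most
\[
C\Big(\fint_{B_r}\|P\|^{3/2}\Big)^{2/3}\,\frac1r\Big(\fint_{B_r}\|a-\ell\|^3\Big)^{1/3}=o(1).
\]

\emph{Step 3 (A pointwise inequality):} Put $G'=G-\hat G$ and $P'=P-P^\sharp$, where
\[
P^\sharp=\alpha\B(\hat F)\hat G+\pl W_1(\hat F)+S^0(\hat F)-\Phi(t,x_0).
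\]
We show that, for a small constant $\lambda>0$,
\begin{multline}\label{eq:key}
(S-\pl W_c(A)):G+\pl h(A-\hat F):G'\\
\le P':G'-\lambda\det P'+C\big(g\omega+|S^0(A)|_{A^*}^2\far+r^{2/3}g\big).
\end{multline}
If $A$ is near, then $S=\pl W_c(A)$ and $P'=\alpha\B(A)G'+Z$ with $|Z|^2\lesssim g\omega+r^{2/3}g$. For small $\lambda$ we get $P':G'-\lambda\det P'\ge c|G'|^2-C|Z|^2$, and \eqref{eq:key} follows from $|\pl h|^2\lesssim\omega$.

If $A$ is far, let $\Theta=gK(A)+|S^0(A)|_{A^*}^2$. Then $P'=S+\alpha\B(A)G+Z$ with $|Z|_{A^*}^2+|\hat G|_A^2\lesssim\Theta$. By Lemma~\ref{lem:algebra},
\begin{align*}
P':G'&\ge S:G+c|G|_A^2-C|S|_{A^*}\Theta^{1/2}-C\Theta,\\
-\det P'&\ge c|S|_{A^*}^2-C|G|_A^2-C\Theta .
\end{align*}
Hence $P':G'-\lambda\det P'\ge S:G+c|G|_A^2-C\Theta$ for small $\lambda$. Since $\pl W_c$ and $\pl h$ are bounded, the left side of \eqref{eq:key} is at most $S:G+c|G|_A^2+C\Theta$. This proves \eqref{eq:key}, as $K(A)\lesssim\omega$.

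\emph{Step 4 (Gronwall argument):} Averaging gives
\[
\av{P':G'}=\av{(P-\hat P):G'},\qquad\av{\det P'}=\av{\det(P-\hat P)}+\det(\hat P-P^\sharp).
\]
Moreover, $\hat P-P^\sharp$ is the average of
\[
P-\alpha\B(\hat F)G-\pl W_1(\hat F)-S^0(\hat F)+\Phi(t,x_0).
\]
This matrix is bounded by $C(1+|G|)|A-\hat F|+r^{1/3}\gamma$ if $A$ is near, and by $C\sqrt{K(A)e}$ if $A$ is far. In both cases it is at most $C\sqrt{e\omega}+r^{1/3}\gamma$. Therefore $|\hat P-P^\sharp|^2\lesssim gX+r^{2/3}g$.

By \ref{C1}, interchanging $A$ and $F$ in the arguments of $W_c$ and $h$ changes averages by $o(1)$. The same is true for the time integrals of $\pl W_c:G$ and $\pl h:G'$, since $\pl W_c$ and $\pl h$ are bounded Lipschitz maps and $G$ is bounded in $L^{3/2}$. By the choice of $x_0$, we have $\av{\omega(F_0,\hat F(0))}=o(1)$. Thus \ref{C2} and the chain rule for $W_c(F)$ and $h(F-\hat F)$ show that, up to $o(1)$, $X(t)$ is bounded by the time integral of the average of the left side of \eqref{eq:key}. With \eqref{eq:null} we obtain, uniformly in $t$,
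\[
X(t)\le o(1)+C\int_0^tgX+C\int_0^t\av{|S^0(A)|_{A^*}^2\far}.
\]
The last integral is at most $C\int_0^tX+o(1)$. In case (a) this follows from \eqref{eq:omega1}. In case (b) it follows from Lemma~\ref{lem:localcoercive}, where $\sup_Id=o(1)$ by \eqref{eq:points} and uniform convergence. As $\int_Ig=O(1)$, Gronwall's lemma yields $\|X\|_{L^\infty(I)}=o(1)$. The last part of Lemma~\ref{lem:points} concludes the proof.
\end{proof}

\subsection{Solutions of the relaxed system}

\begin{proposition}[Relaxed system]\label{prop:relaxed}
For each $\eps$, system \eqref{eq:relaxed} has a distributional solution such that $y(0)=y_0$, each $y(t)$ is admissible with $y(t)=y_0$ on $Q\setminus\Omega$, and $|\pl W_1(F)|_{F^*}\in L^2(I;L^2_{\rm loc}(\Omega))$. It satisfies \eqref{eq:energy} for all $t$, with $\mathcal E$ in place of the kinetic energy. Uniformly in $\eps$,
\begin{equation}\label{eq:uniform}
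\sup_I\Big(\mathcal E+\int_Q(W_1+\Gamma)(F)\Big)+\int_I\int_Q|G|_F^2\le C .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1 (The limit $n\to\infty$):} Fix $N$. By Proposition~\ref{prop:discrete} and \eqref{eq:holder}, a subsequence satisfies $y_n\rightharpoonup y$ in $H^1(I;W^{1,3/2}(Q))$ and $y_n(t)\rightharpoonup y(t)$ in $H^1(Q)$ for every $t$. We have $\det A_n(t)-\det F_n(t)\to0$ in $L^1$. Hence $(A_n^-,\det A_n)(t)\to(F^-,J)(t)$ in distributions. Mollification, Jensen's inequality, and Fatou's lemma give $\int_Q\Gamma^-(F(t))\le C$. So $y(t)$ is admissible, and $\Gamma(F)\in L^\infty(I;L^1)$ by Lemma~\ref{lem:homeo}.

Proposition~\ref{prop:compact}(a) now applies on every square in $Q\setminus\pl\Omega$. Thus $F_n\to F$ and $A_n\to F$ in $L^\infty(I;L^1(Q))$, and a.e.\ along a subsequence. By Egorov's theorem, outside a set of small measure the $A_n$ converge uniformly and eventually lie in a compact subset of $\GL$. The fields $G_n$, $\B(A_n)G_n$, and $S_n$ are bounded in $L^2(I;L^{3/2})$. Therefore
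\[
\B(A_n)G_n\rightharpoonup\B(F)G,\qquad S_n\rightharpoonup\pl W_1(F),
\]
the integrals of $\B(A_n)G_n:G_n$ and $|S_n|_{A_n^*}^2$ are lower semicontinuous, and those of $S_N^0(A_n):G_n$ converge. The terms involving $z_n$ are linear or convex.

We denote the limit by $y_N$. The field
\[
P_N=\alpha_N\B(F_N)G_N+\pl W_1(F_N)+S_N^0(F_N)-\Phi_N
\]
is divergence free, and $|G_N|_{F_N}$ and $|\pl W_1(F_N)|_{F_N^*}$ belong to $L^2(I\times Q)$. From \eqref{eq:discreteenergy} we get, for all $t$,
\begin{equation}\label{eq:energyN}
\mathcal E_N(t)+\int_QW_1(F_N(t))+\int_0^t\int_Q\big(\alpha_N\B(F_N)G_N+S_N^0(F_N)-\mathcal Bf\big):G_N\le\mathcal E_N(0)+\int_QW_1(F_0).
\end{equation}

\emph{Step 2 (Bounds independent of $N$):} By Lemmas~\ref{lem:algebra} and \ref{lem:homeo},
\[
\int_Q|S_N^0(F_N)|^2_{F_N^*}\lesssim\int_Q\Gamma(F_N)\lesssim1+\int_QW_1(F_N)
\]
with constants independent of $N$ and $\eps$. Gronwall's lemma in \eqref{eq:energyN} gives \eqref{eq:uniform} for $y_N$, even with the weight $\alpha_N$ in the last integral. For fixed $\eps$, it follows that $\gamma_N$ is bounded in $L^2(I)$.

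Next we bound the stress in the interior. Fix a time and a ball $B_{2r}\Subset\Omega$, and put
\[
Y(s)=\int_{B_s}|P_N|_{F_N^*}^2,\qquad E=\gamma_N^2+\int_\Omega|G_N|_{F_N}^2 .
\]
Both are finite for a.e.\ time. Since $|\pl W_1|\lesssim(W_1+\Gamma)\Lambda\lesssim(W_1+\Gamma)^2$, we have $\|P_N\|_{L^{1/2}(\Omega)}^2\lesssim E$. Let $r\le s<s'\le2r$, and let $\phi$ be a cut-off between $B_s$ and $B_{s'}$. Write $\cof P_N=\nabla w$, where $w$ has mean zero on $B_{s'}$. Lemma~\ref{lem:test} and the embedding $W^{1,4/3}\subset L^4$ give
\[
-2\int\phi\det P_N=\int P_N:(w\otimes\nabla\phi)\lesssim\frac{\|P_N\|_{L^{4/3}(B_{s'})}^2}{s'-s}\lesssim\frac{Y(s')^{15/16}E^{1/16}}{s'-s}.
\]
In the last step we interpolated between $L^{3/2}$ and $L^{1/2}$ and used \eqref{eq:holder}. By \eqref{eq:det} and Young's inequality,
\[
Y(s)\le\tfrac12Y(s')+CE\big(1+(s'-s)^{-16}\big).
\]
The usual iteration \cite[Lemma~6.1]{Giusti} yields $Y(r)\le C_rE$. Hence $|\pl W_1(F_N)|_{F_N^*}$ is bounded in $L^2(I;L^2_{\rm loc}(\Omega))$.

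\emph{Step 3 (The limit $N\to\infty$):} A subsequence of $(y_N)$ converges to some $y$, uniformly and weakly in $H^1(I;W^{1,3/2}(Q))$. As in Step~1, each $y(t)$ is admissible. Since $M_N\to\infty$, we have $G_N\to0$ in $L^1(I\times(Q\setminus\Omega))$. The set $Q\setminus\overline\Omega$ is connected, so the normalization in $\mathcal V$ gives $y=y_0$ there.

By Lemma~\ref{lem:points}, the chain rule for $W_1(F_N)$ holds along a.e.\ material point. Thus Proposition~\ref{prop:compact}(b) applies on every square compactly contained in $\Omega$, and $F_N\to F$ in $C(I;L^1(Q))$. We pass to the limit as in Step~1, locally in $\Omega$ for the equation and on $Q$ for \eqref{eq:energyN}. The functions $S_N^0(F_N):G_N$ are equi-integrable, because $\vartheta<1$ in Lemma~\ref{lem:algebra}. The contributions of $Q\setminus\Omega$ to the stored energy cancel. The chain rule for $W_0$ and \eqref{eq:BR} then give the energy inequality.
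\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $\rho=0$]
Proposition~\ref{prop:relaxed} and Lemma~\ref{lem:homeo} give all assertions except \eqref{eq:local}. For the latter, apply Lemma~\ref{lem:test} to $P-\mathcal Bf$ and $\phi u$ with $\phi\in C_c^\infty(\Omega)$, and use $\pl_tW(F)=\pl W(F):G$.
\end{proof}

\section{Inertial effects}\label{sec:inertia}

Let $\rho>0$ and assume \ref{W5}. We let $\eps\to0$ in Proposition~\ref{prop:relaxed}. The $L^2$-bound on the stress depends on $\eps$, so we first find a substitute. In applications of H\"older's inequality we use that $\Lambda(F)$ is bounded in $L^\infty(I;L^{98}(\Omega))$ by \eqref{eq:uniform}, and hence $\Lambda(F)\circ\xi$ is bounded in $L^\infty(I;L^{96}(\Omega'))$. We write
\[
S=\pl W_1(F),\qquad P=\bP(F,G)-\mathcal Bf,\qquad\text{so that}\quad\rho\,\pl_tz=\diver P .
\]

\begin{lemma}[Higher integrability]\label{lem:higher}
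The fields $S$ and $P$ are bounded in $L^{7/5}(I;L^{7/5}_{\rm loc}(\Omega))$, uniformly in $\eps$.
\end{lemma}

\begin{proof}
We work in $\Omega'$ and write $\|\cdot\|_s$ for the norm of $L^s(\Omega')$. The velocity $v=u\circ\xi$ is bounded in $L^2(I;H^1(\R^2))$ and vanishes outside $\Omega'$. The Cauchy stress associated with $P$ is $\sigma_1+\sigma_2$, where $\sigma_1=(J^{-1}\Kir(F))\circ\xi$ is bounded in $L^\infty(I;L^1)$ and $\sigma_2$ is bounded in $L^2(I;L^2)$.

Let $\phi\in C_c^\infty(\Omega;[0,1])$ satisfy $|\nabla\phi|\lesssim\phi^{3/4}$. Define
\[
\Sigma=(\phi\circ\xi)\sigma_1^-,\qquad b=(1+|\Sigma|^2)^{-1/4}\Sigma,\qquad m(t)=\|\Sigma(t)\|_{3/2}.
\]
For fixed $\eps$ we know that $m\in L^2(I)$. Moreover, $\|b\|_3\le m^{1/2}$ and $\|b\|_2\le C$. Let $\mathcal C$ be the Cauchy transform, normalized by $(\nabla\mathcal Cb)^-=b$. It maps $L^s(\Omega')$ boundedly into $W^{1,s}_{\rm loc}(\R^2)$, and $\|\nabla\mathcal Cb\|_s\le C_s\|b\|_s$. Put $\psi=\mathcal Cb$, which is bounded in $L^\infty(I;L^s)$ for all $s<\infty$. By Lemma~\ref{lem:test}, applied to $P+\rho\mathcal B\pl_tz$, we may test the equation with $\varphi=\phi\,\psi\circ y$.

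\emph{Step 1 (The stress term):} We have $\Sigma:b\ge|\Sigma|^{3/2}-1$. By \ref{W4} and \ref{W5},
\[
\int_{\Omega'}(\phi\circ\xi)(\sigma_1+\sigma_2):\nabla\psi\ge(1-\kappa C_3)m^{3/2}-C-C\|\sigma_2\|_2\ge\tfrac12m^{3/2}-C-C\|\sigma_2\|_2 .
\]
The term containing $\nabla\phi$ is bounded by
\[
C\big\|(\phi\circ\xi)^{3/4}(\sigma_1+\sigma_2)\big\|_{4/3}\|\psi\|_8\|\nabla\xi\|_8\lesssim m^{3/4}\|\sigma_1\|_1^{1/4}+\|\sigma_2\|_2 .
\]

\emph{Step 2 (The inertial term):} Along a.e.\ material point, $J\,b\circ y$ is absolutely continuous in time. A change of variables gives
\[
\pl_tb+\pl_j(bv_j)=q\quad\text{in }\mathcal D'((0,T)\times\R^2),\qquad q:=\big(J^{-1}\pl_t(J\,b\circ y)\big)\circ\xi .
\]
By \ref{W4} and \ref{W5}, $|q|\lesssim(\Lambda\circ\xi)^4(1+|\Sigma|)^{1/2}|\nabla v|$. Since $\frac1{24}+\frac13+\frac12=\frac78$ and $\|v\|_{24}\lesssim\|\nabla v\|_2$, we find
\[
\|q\|_{8/7}+\|b\otimes v\|_{8/3}+\|\nabla\psi\,v\|_{8/3}\lesssim(1+m)^{1/2}\|\nabla v\|_2 .
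\]
As $W^{1,8/7}\subset L^{8/3}$, the function $\pl_t\psi=\mathcal Cq-\pl_j\mathcal C(bv_j)$ satisfies the same bound in $L^{8/3}$. Composition with $y$ maps $L^{8/3}(\Omega')$ boundedly into $L^2(\Omega)$. Mollifying $\psi$, we deduce that $\varphi\in W^{1,1}(I;L^2(\Omega))$, with
\[
\pl_t\varphi=\phi\,(\pl_t\psi+\nabla\psi\,v)\circ y,\qquad\|\pl_t\varphi\|_{L^2(\Omega)}\lesssim(1+m)^{1/2}\|\nabla v\|_2 .
\]
Both $z$ and $\varphi$ are bounded in $L^\infty(I;L^2(\Omega))$. Integrating by parts in time and using Step~1, we obtain
\[
\int_Im^{3/2}\lesssim1+\int_Im^{3/4}+\int_I(1+m)^{1/2}\|\nabla v\|_2 .
\]
So $m$ is bounded in $L^{3/2}(I)$. Since $S=(\sigma_1\circ y)\cof F$, H\"older's inequality gives $\|\phi S\|_{L^{7/5}(\Omega)}\lesssim m$. Finally, $P-S$ is bounded in $L^2(I;L^{3/2}(\Omega))$ by \eqref{eq:holder}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $\rho>0$]
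Let $y_n$ be the solution from Proposition~\ref{prop:relaxed} for $\eps=\eps_n\to0$.

\emph{Step 1 (Weak limits):} Along a subsequence, $y_n\to y$ uniformly, $G_n\rightharpoonup G$ in $L^2(I;L^{3/2})$, and $P_n\rightharpoonup\bar P$ in $L^{7/5}(I;L^{7/5}_{\rm loc})$. As before, each $y(t)$ is admissible. By \eqref{eq:uniform}, $z_n-u_n\to0$ in $L^2(I\times\Omega)$. The bound on $\Lambda$ shows that $u_n$ is bounded in $L^2(I;W^{1,7/4})$, and $\pl_tz_n$ is locally bounded in $L^{7/5}(I;W^{-1,7/5})$. The Aubin--Lions argument gives $u_n\to u$ in $L^2(I;L^6(\Omega))$. In particular, $\rho\,\pl_tu=\diver\bar P$.

For $\phi\in C_c^\infty((0,T)\times\Omega)$, test the equation for $y_n$ with $\phi$ times a component of $y_n$, and do the same for the limit equation. All terms other than the one containing $P_nF_n^T$ converge to their counterparts. Hence
\begin{equation}\label{eq:divcurl}
P_nF_n^T\to\bar PF^T\quad\text{in distributions}.
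\end{equation}
By \ref{W3}, $P_nF_n^T$ is also bounded in $L^2(I;L^1(\Omega))$.

\emph{Step 2 (Choice of the point):} Fix a square $B\Subset\Omega$ and let $k_n=\sup_I\Lambda(F_n)$. Since $|\pl_t\Lambda(F_n)^9|\lesssim\Lambda(F_n)^{10}|G_n|_{F_n}$, the functions
\[
m_n=k_n^9+\int_I\big(|G_n|_{F_n}^2+|S_n|^{7/5}+\Gamma(F_n)\big)\,dt
\]
are bounded in $L^1(B)$. We may assume that they converge weakly$^*$ to a measure. The spatial velocities $v_n$ converge weakly in $L^2(I;H^1)$ to some $v$. By uniform convergence of $y_n$ and the bound on $J_n^{-1}$, we have $u=v\circ y$, so $|G|_F\in L^2(I\times B)$. Thus $k=\sup_I\Lambda(F)$ lies in $L^9(B)$, and $G/k\in L^2(B;L^2(I))$.

Fix $x_0$ as in Lemma~\ref{lem:points} such that the limit measure has finite upper density at $x_0$, and such that $x_0$ is a Lebesgue point of $k$, $G/k$, $u_0$, and $W_1(F_0)$ in their respective spaces. Let $\mathcal N=F_*(I)$, $G_*=\pl_tF_*$, and $L_*=G_*F_*^{-1}\in L^2(I)$. Denote by $\|\cdot\|_{a,b}$ the (quasi)norm of $L^a(I;L^b(B_r))$ with normalized measure on $B_r$. Writing $G=k\,(G/k)$, and interpolating \eqref{eq:points} with the bound on $k$, we get
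\begin{equation}\label{eq:lebesgue}
\|G-G_*\|_{2,3/2}+\|F-F_*\|_{\infty,6}\to0\qquad\text{as }r\to0 .
\end{equation}
Let $\Pi$ be the orthogonal projection in $L^2(\eta\,dx)$ onto affine maps. By \eqref{eq:lebesgue}, the Sobolev--Poincar\'e inequality, and the strong convergence of $u_n$,
\begin{equation}\label{eq:projection}
r^{-1}\|u_n-\Pi u_n\|_{2,6}+\|\nabla\Pi u_n-G_*\|_{L^2(I)}=o(1).
\end{equation}
Test the equation with $\eta(u_n-\Pi u_n)$, which is allowed by Lemma~\ref{lem:test}. As $u_n=z_n+\eps_n\pl_tz_n$, we have $\av{\pl_tz_n\cdot(u_n-\Pi u_n)}\ge\frac12\frac d{dt}\av{|z_n-\Pi z_n|^2}$. Hence, uniformly in $t$,
\begin{equation}\label{eq:flux}
\int_0^t\av{P_n:(G_n-\nabla\Pi u_n)}\le o(1)\big(1+\|P_n\|_{2,6/5}\big).
\end{equation}

\emph{Step 3 (Bounds on all small scales):} Let
\[
Y(r)=\limsup_{n\to\infty}\sup_I\fint_{B_r}(W_1+\Gamma)(F_n)\le Cr^{-2}.
\]
We have $|S_n|\lesssim k_n(W_1+\Gamma)(F_n)$ and $\fint_{B_r}m_n=O(1)$. Thus $\limsup_n\|S_n\|_{\infty,9/10}\lesssim Y(r)$ for small $r$. Moreover,
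\[
\|S_n\|_{2,6/5}\le\|S_n\|_{\infty,9/10}^{3/10}\|S_n\|_{7/5,7/5}^{7/10},\qquad\int_I\fint_{B_r}|P_n-S_n|_{F_n^*}^2=O(1).
\]
Consequently, $\limsup_n\|P_n\|_{2,6/5}\lesssim1+Y(r)^{3/10}$. Since $S_n:G_n=\pl_tW_1(F_n)$, estimates \eqref{eq:projection} and \eqref{eq:flux} imply
\[
\limsup_{n\to\infty}\sup_I\av{W_1(F_n)}\lesssim1+Y(r)^{3/10}.
\]
Now apply Lemma~\ref{lem:localcoercive} with $\hat F=F_*$. Here $\omega\lesssim k_n+W_1(F_n)$, and $\sup_Id=o(1)$ by \eqref{eq:points}. For all small $r$ we get
\[
Y(r/2)\le C+CY(r)^{3/10}+\tfrac14Y(r)\le C+\tfrac12Y(r).
\]
So $Y$ remains bounded as $r\to0$, and $\|P_n\|_{2,6/5}=O(1)$.

\emph{Step 4 (Strong convergence):} We claim that, uniformly in $t$,
\begin{equation}\label{eq:dynkey}
\int_0^t\big\langle\big(\bP(F_n,G_n)-\bP(F_*,G_*)\big):(G_n-L_*F_n)\big\rangle\le o(1).
\end{equation}
The integrand is the average of
\[
P_n:(G_n-\nabla\Pi u_n)+P_n:(\nabla\Pi u_n-L_*F_n)+\big(\mathcal Bf-\bP(F_*,G_*)\big):(G_n-L_*F_n).
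\]
The first term is handled by \eqref{eq:flux} and Step~3. For fixed $r$, the averages $\av{P_n}$ and $\av{P_nF_n^T}$ converge weakly in $L^2(I)$, and $\nabla\Pi u_n$ converges strongly. By \eqref{eq:divcurl}, the integral of the second term therefore tends, uniformly in $t$, to $\int_0^t\av{\bar P:(\nabla\Pi u-L_*F)}$. This vanishes as $r\to0$, by \eqref{eq:lebesgue}, \eqref{eq:projection}, and the bound on $\|\bar P\|_{2,6/5}$. The third term is linear in $(F_n,G_n)$, so it contributes $o(1)$ by \eqref{eq:lebesgue}. This proves \eqref{eq:dynkey}.

Let $X=\av{\omega(F_n,F_*)}$, so that $X(0)=o(1)$. Lemma~\ref{lem:localcoercive} and Step~3 give $\av{\Gamma(F_n)\far}\lesssim X+o(1)$, uniformly in time. By Lemma~\ref{lem:pointwise} and \eqref{eq:dynkey},
\[
X(t)\le o(1)+C\int_0^t(1+|G_*|^2)X .
\]
Hence $\sup_IX=o(1)$. By Lemma~\ref{lem:points} and equicontinuity, $F_n\to F$ in $C(I;L^1(\Omega))$. As in Step~1 of Proposition~\ref{prop:relaxed}, now using Lemma~\ref{lem:higher}, we identify $\bar P=\bP(F,G)-\mathcal Bf$ and obtain \eqref{eq:weak}. The functions $W_0(F_n(t))$ are equi-integrable, so \eqref{eq:energy} follows by lower semicontinuity. Lemma~\ref{lem:homeo} gives the remaining assertions.
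\end{proof}

\section{Uniqueness and examples}\label{sec:last}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Let $\mathcal N$ be the range of $\tilde F$ and put $\omega=\omega(F,\tilde F)$. We apply \eqref{eq:CZ} to $y-\tilde y$ and to $\xi-\tilde\xi$, which vanish on $\pl\Omega$ and $\pl\Omega'$, respectively. Note that $\nabla\tilde\xi\circ y=\tilde F^{-1}+O(|y-\tilde y|)$. Using \eqref{eq:omega1}--\eqref{eq:omega2} and the inequalities of Morrey and Poincar\'e, we obtain
\begin{equation}\label{eq:globalcoercive}
\int_\Omega\big(|F-\tilde F|^2+|y-\tilde y|^2+\Gamma(F)\far\big)\lesssim\int_\Omega\omega .
\end{equation}

Let $\tilde v=\tilde u\circ\tilde\xi$, $w=\tilde v\circ y$, and $L=\nabla\tilde v\circ y$, so that $\nabla w=LF$. We may use $w$ as a test function in \eqref{eq:weak} on $(0,t)$ for a.e.\ $t$. To see this, first multiply $\tilde v$ by a cut-off near $\pl\Omega'$. The gradients remain bounded because $\tilde v=0$ on $\pl\Omega'$, and the cut-off can be removed because $\bP(F,G)F^T\in L^1(I\times\Omega)$.

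Subtract from \eqref{eq:energy} this identity and the equation for $\tilde y$ tested with $u-w$. With \eqref{eq:BR} and the chain rules for $W_0+W_c$ and $|w|^2$, we arrive at
\begin{multline*}
\int_\Omega\Big(\frac\rho2|u-w|^2+(W_1-W_c)(F)\Big)(t)\\
+\int_0^t\int_\Omega\Big[\big(\bP(F,G)-\bP(\tilde F,\tilde G)\big):(G-LF)-\pl(W_1-W_c)(F):G\Big]
\le\rho\int_0^t\int_\Omega(\pl_t\tilde u-\pl_tw)\cdot(u-w).
\end{multline*}
The term $\pl W_1(F):G$ cancels in the bracket, which is therefore integrable. The regularity of $\tilde y$ gives
\[
|\pl_t\tilde u-\pl_tw|\lesssim|y-\tilde y|+|u-w|,\qquad|L\tilde F-\tilde G|\lesssim|y-\tilde y|.
\]
By Lemma~\ref{lem:pointwise} and \eqref{eq:globalcoercive}, the function $X=\int_\Omega\frac\rho2|u-w|^2+\omega$ satisfies $X(t)\le C\int_0^tX$. Hence $X=0$ and $y=\tilde y$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:example}]
Take $p\ge\max\{100,2l+4\}$, which gives \ref{W2}. Up to a constant factor, the second term in \eqref{eq:example} is
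\[
\Psi=\Gamma^-K^a=g(J)w(K),\qquad g(J)=J^{p/2}+J^{1-p/2},\quad w(K)=(K-1)^{p/2}K^a .
\]
It is $C^2$, frame indifferent, vanishes on conformal matrices, and dominates $\Gamma^-$. Its Kirchhoff stress has the eigenvalues $Jg'w\pm gw'\sqrt{K^2-1}$. Here $|Jg'|\le\frac p2g$ and
\[
\frac{w'}{w}\sqrt{K^2-1}=\frac p2\sqrt{\frac{K+1}{K-1}}+a\frac{\sqrt{K^2-1}}K\ge\sqrt{2pa}.
\]
So \ref{W4} holds with $\kappa=\sqrt{p/(8a)}$, which is as small as we wish for large $a$.

Let $\mu=|F^-|/|F|$, so that $K=(1-2\mu^2)^{-1}$. The above formulas show that $|\Kir|$ is comparable to $\Psi/\mu$, and one more differentiation gives $|\pl\Kir[LF]|\lesssim\Psi|L|/\mu^2$. If $\mu\le8^{-1/2}$, then $\Psi\lesssim\mu^p\Gamma$. Hence $|\Kir|\lesssim\Psi+\Gamma$ in all cases. The last bound in \ref{W5} is immediate if $\mu\ge1/\Lambda$. Otherwise $\mu\le8^{-1/2}$ and $\Psi/\mu^2\lesssim\mu^{p-2}\Lambda^p\le\Lambda^2$. This proves the first claim.

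For the second claim, choose $M$ such that $\Psi\le M$ on the given compact set. Let $W_1=\beta(\Psi)$, where $\beta$ is smooth and nondecreasing, $\beta=0$ on $[0,M]$, and $\beta'=1$ on $[M+1,\infty)$. This multiplies the stress by a bounded nonnegative scalar, so \ref{W3} and \ref{W4} persist. On $\{\Psi\le M+1\}$, the same case distinction gives $\Psi/\mu\lesssim\Lambda$ and $\Psi/\mu^2\lesssim\Lambda^2$. Hence \ref{W5} persists as well.
\end{proof}

\end{document}
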